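\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\Hm}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Pp}{\mathcal P^+_n}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{Penrose inequalities for mean convex domains in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We bound the area of the necks of mean convex domains in $\R^{n+1}$. We prove, with the optimal rate, a conjecture of Gromov on domains which contain the unit ball and have mean curvature at least $n-\eps$. For domains with an asymptotically flat end we prove the extrinsic Penrose inequality, with its equality case, in every dimension.
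\end{abstract}

\section{Introduction}

This paper is about the size of the necks through which a mean convex domain can be continued. Throughout, $n\geq2$ and $\Omega\subset\R^{n+1}$ is a domain with smooth nonempty boundary, outer normal $N$ and mean curvature $H$, normalized so that $H=n$ for the unit ball $B_1$. The volume of the unit ball of $\R^n$ is $\omega_n$.

If $\Omega\supset B_1$ and $H\geq n$, then $\Omega=B_1$. If only $H\geq n-\eps$, then $\Omega$ may be unbounded. Gromov showed that the boundary then surrounds $B_1$ up to narrow holes. Motivated by the Penrose inequality, he conjectured that the holes also have small total area \cite[Section 3, Conjecture 5]{G}. Precisely, if $\Omega_i\supset B_1$ and $H\geq\mu_i\to n$ on $\partial\Omega_i$, there should be smooth compact domains $B_i'$ with
$$
\bigcap_iB_i'=\overline B_1\qquad\text{and}\qquad\Hm^n(\partial B_i'\cap\overline\Omega_i)\to0 .
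$$
Our first result proves this conjecture.

\begin{theorem}\label{th1}
There are $\eps_0,C>0$, depending only on $n$, with the following property. If $\Omega\supset B_1$ and $H\geq n-\eps$ with $0<\eps\leq\eps_0$, then there is a smooth compact star-shaped domain $B'$ such that
$$
B_1\subset B'\subset B_{1+C\sigma(\eps)},\qquad \Hm^n(\partial B'\cap\overline\Omega)\leq C\eps^{\frac n{n-1}} .
$$
Here $\sigma(\eps)=\eps^{1/(n-1)}$ if $n\geq3$ and $\sigma(\eps)=\eps\log(1/\eps)$ if $n=2$.
\end{theorem}

The exponent $\frac n{n-1}$ is optimal, see Section \ref{Sec2}. We do not determine the best $C$, but we do find the sharp constant in the corresponding asymptotically flat problem. Its setting is as follows.

\begin{itemize}
\item[(H1)] $D\subset\overline\Omega$ is a nonempty, compact, smooth, embedded minimal hypersurface, possibly disconnected, which meets $\partial\Omega$ orthogonally along $\partial D=D\cap\partial\Omega$. The set $M$ is a component of $\Omega\setminus D$ lying on one side of $D$, and $\partial M=S\cup D$, where $S\subset\partial\Omega$ is connected and has boundary $\partial D$.
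\item[(H2)] $H\geq0$ on $S$.
\item[(H3)] Outside a compact set, $M$ coincides with $\{(y,x_{n+1}):x_{n+1}>\psi(y)\}$, where $\psi\in C^\infty(\R^n)$ and $\nabla\psi\to0$ at infinity.
\end{itemize}
The exterior mass is
\begin{equation}\label{mass}
m=\lim_{r\to\infty}\frac1{n\omega_n}\int_{|y|=r}\frac{\partial_r\psi}{\sqrt{1+|\nabla\psi|^2}} .
\end{equation}
By (H2) the integral is nondecreasing for large $r$, so $m\in(-\infty,+\infty]$ is well defined. Let $\mathcal U$ be the class of sets $U\subset M$ of locally finite perimeter, up to null sets, such that $M\setminus U$ is bounded. Put
$$
\A(U)=P(U;\Omega),\qquad A_0=\inf_{\mathcal U}\A .
$$
Note that $\A(M)=|D|$. We call $D$ \emph{outermost} if $M$ is the only minimizer of $\A$. In that case $A_0=|D|$.

\begin{theorem}\label{th2}
Assume {\rm(H1)-(H2)-(H3)}. Then
\begin{equation}\label{penrose}
m\geq\left(\frac{A_0}{\omega_n}\right)^{\frac{n-1}n}.
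\end{equation}
If $D$ is outermost, equality holds if and only if $S$ is a half-catenoid and $D$ is the disc spanning its neck.
\end{theorem}

For $n=2$ this is the extrinsic Penrose inequality conjectured by Huisken, see \cite{V}, and proved by Eichmair and Koerber \cite{EK}. Their argument rests on the Gauss--Bonnet theorem. We know of no earlier proof for $n\geq3$.

The envelope in the first proof resembles the barrier of Birindelli and Galise \cite{BG}, and one step of the second follows their use of truncated Laplacians. They control a whole class of degenerate equations by one supersolution of a truncated Laplacian. It is the infimum of congruent copies of a single function, and it inherits from them both the differential inequality and a modulus of continuity.

In Theorem \ref{th1} the difficulty is that $\partial\Omega$ has no bound on its curvature, area or topology. We take the lower envelope of rotated and dilated copies of $\partial\Omega$. (Intersections of rotated copies also appear in \cite{G}, as a symmetrization.) The result is a Lipschitz supersolution of a uniformly elliptic equation. Its slope is bounded from below wherever it leaves $\partial\Omega$, so a gradient estimate measures the holes.

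In Theorem \ref{th2} we follow \cite{EK} in joining $D$ to infinity by minimal capillary hypersurfaces, and in deriving a monotone quantity from the second variation. Two obstacles arise in higher dimension. The first is the loss of Gauss--Bonnet. We replace it by Reilly's formula \cite{Re} for the torsion function, as used by Ros \cite{Ro}, and we test with the square root of Weinberger's $P$-function \cite{W}. The second is that the hypersurfaces may be singular. Here we use supersolutions of the truncated Laplacian, which are barriers on all minimal hypersurfaces at once.

Section 2 contains the extremal examples and some tools. The two theorems are proved in Section 3, and Section 4 extends the first one to space forms.

\section{Examples and preliminary results}\label{Sec2}

\subsection{Examples}

The domain $\{|y|<\rho(x_{n+1})\}$ has constant mean curvature $H$ when $\rho$ solves an ODE with first integral
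\begin{equation}\label{first}
\frac{\rho^{n-1}}{\sqrt{1+\rho'^2}}-\frac Hn\rho^n=\text{const}.
\end{equation}

\noindent\textbf{1. Unduloids.}
Take $H=n-\eps$ with $0<\eps<1$, and the periodic solution with $\max\rho=\rho(0)=1$. The constant in \eqref{first} is $\eps/n$. Hence $(1+\rho'^2)^{-1/2}\geq\rho$, which says that $\sqrt{1-\rho^2}$ is $1$-Lipschitz. Therefore $\Omega\supset B_1$. Also $\rho^{n-1}\geq\eps/n$, so $\Omega$ contains an infinite cylinder of radius $(\eps/n)^{1/(n-1)}$. Each vertical line in this cylinder meets the boundary of any bounded $B'\supset B_1$ twice. Thus
$$
\Hm^n(\partial B'\cap\Omega)\geq2\omega_n(\eps/n)^{\frac n{n-1}} .
$$

\noindent\textbf{2. Half-catenoids.}
Take $H=0$, $\min\rho=\rho(0)=b$ and $M=\Omega\cap\{x_{n+1}>0\}$. Then $m=b^{n-1}$ by \eqref{first}, and vertical projection gives $A_0=|D|=\omega_nb^n$. So equality holds in \eqref{penrose}.

\subsection{Preliminary results}

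For a function $v$ on $\Sn$ let $W=\sqrt{1+|\nabla v|^2}$ and $\Lo v=\dv(\nabla v/W)$. The mean curvature $H_v$ of the radial graph $x=e^{v(\xi)}\xi$ satisfies
\begin{equation}\label{radial}
|x|H_v=\frac nW-\Lo v .
\end{equation}

\begin{proposition}[\textbf{Gradient estimate}]\label{grad}
There are $\ell\in(0,1)$ and $C$, depending only on $n$, such that if $|\nabla v|\leq\ell$ and $\Lo v\leq\eps$ in the sense of distributions on $\Sn$, then
\begin{equation}\label{weak}
\int_K|\nabla v|\leq C\eps|K|^{1/n}\qquad\text{for every measurable }K\subset\Sn .
\end{equation}
\end{proposition}

\begin{proof}
The quantity $\|F\|_*=\sup_K|K|^{-1/n}\int_K|F|$ is a norm on weak $L^{n/(n-1)}$. The distribution $\Lo v$ is bounded above by $\eps$ and has zero mean, so it is a measure of total variation at most $2\eps|\Sn|$. We have
$$
\nabla v=\nabla\Delta^{-1}(\Lo v)+\nabla\Delta^{-1}\dv\big((1-W^{-1})\nabla v\big).
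$$
The gradient of the Green function is bounded by $C|\xi-\xi'|^{1-n}$, so the first term has norm at most $C\eps$. By the Calder\'on--Zygmund theorem, $\nabla\Delta^{-1}\dv$ is bounded on $L^p(\Sn)$ for $1<p<\infty$. By interpolation it is bounded for $\|\cdot\|_*$. Hence $\|\nabla v\|_*\leq C\eps+C\ell^2\|\nabla v\|_*$, and we choose $\ell$ with $C\ell^2\leq\frac12$.
\end{proof}

The truncated Laplacian $\Pp(X)$ of a symmetric matrix of order $n+1$ is the sum of its $n$ largest eigenvalues, that is, its largest trace on a hyperplane. On any minimal hypersurface $\Sigma$ one has $\Delta_\Sigma w\leq\Pp(\nabla^2w)$. Let $d$ be the distance to $\partial\Omega$.

\begin{proposition}[\textbf{Barriers}]\label{bar}
The function $w_0=(R^2-|x|^2)/(2n)$ satisfies $\Pp(\nabla^2w_0)=-1$. If $K\subset S\setminus D$ is compact and {\rm(H2)} holds, then for large $\Lambda$ the function $w_1=1-e^{-\Lambda d}$ satisfies $\Pp(\nabla^2w_1)\leq0$ in $M$ near $K$.
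\end{proposition}

\begin{proof}
The first claim is clear. Near $K$ we have $\Delta d\leq0$ and $\nabla^2d\,\nabla d=0$. So if $\Lambda\geq|\nabla^2d|$ and $|\nu|=1$, the trace of $\nabla^2d$ on $\nu^\perp$ is at most $\Lambda(1-(\nu\cdot\nabla d)^2)$. This is the trace of $\Lambda\nabla d\otimes\nabla d$ on $\nu^\perp$.
\end{proof}

For $c=\cos\theta$ with $\theta\in(0,\frac\pi2)$, and for $U\in\mathcal U$, define the wetted area and the capillary energy by
$$
\W(U)=\Hm^n(S\setminus\partial^*U),\qquad J_c(U)=\A(U)-c\,\W(U).
$$
Under perturbations in a fixed bounded set, $J_c$ differs by a constant from the localized functional
\begin{equation}\label{local}
(1-c)P(U;\Omega)+c\,P(U).
\end{equation}
We write $\overline U$ for the support of the characteristic function of $U$. The next statement collects known facts. For a), see \cite{Ma} in the interior and \cite{DM1,DM2} at the boundary. For b), see \cite{RS,WX}.

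\begin{theorem}[\textbf{Capillary minimizers}]\label{cap}
Let $U$ minimize $J_c$ in $\mathcal U$, with $\overline U\cap D=\emptyset$, and let $\Sigma$ be the closure of $\Omega\cap\partial^*U$.
\begin{itemize}
\item[a)] One has $\Hm^n(\Sigma\cap B_r(x))\leq Cr^n$. There is a closed set $\Z\subset\Sigma$ with $\Hm^{n-2}(\Z\cap S)=0$ and $\dim(\Z\setminus S)\leq n-7$, such that $\Sigma_0=\Sigma\setminus\Z$ is a smooth minimal hypersurface with boundary $\Gamma=\Sigma_0\cap S$. Along $\Gamma$,
\begin{equation}\label{young}
\eta=\cos\theta\,\bar\eta+\sin\theta\,N,
\end{equation}
where $\eta$ and $\bar\eta$ are the outer conormals of $\Sigma_0$ and of the wet set $S\setminus\overline U$.
\item[b)] Let $\nu$ be the normal of $\Sigma_0$ pointing into $U$, and let $\II=\nabla\nu$. For $\varphi\in C_c^\infty(\Sigma_0)$, not necessarily zero on $\Gamma$, there is a variation $U_t\in\mathcal U$ with normal speed $\varphi$ such that
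$$
\W(U_t)=\W(U)+\frac t{\sin\theta}\int_\Gamma\varphi+o(t),\qquad J_c(U_t)=J_c(U)+\frac{t^2}2Q(\varphi)+o(t^2).
$$
Here $Q(\varphi)=\int_{\Sigma_0}(|\nabla\varphi|^2-|\II|^2\varphi^2)-\int_\Gamma q\varphi^2$ and $q\sin\theta=\nabla_{\bar\eta}N\cdot\bar\eta+\cos\theta\,\II(\eta,\eta)$.
\end{itemize}
\end{theorem}

Let $H_\Gamma=\dv_\Gamma\eta$. Taking the divergence along $\Gamma$ of $N=\sin\theta\,\eta-\cos\theta\,\nu$, and using minimality, we get
\begin{equation}\label{q}
q=\frac H{\sin\theta}-H_\Gamma .
\end{equation}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\ell$ be given by Proposition \ref{grad}. For $\delta\in[0,1]$ and $\xi\in\Sn$ set
\begin{equation}\label{env}
v_\delta(\xi)=\min\left\{t+\ell\sqrt{\delta^2+|\xi-\xi'|^2}\;:\;\xi'\in\Sn,\ e^t\xi'\notin\Omega\right\},\qquad v=v_0 .
\end{equation}
These functions are nonnegative and $\ell$-Lipschitz, and $v\leq v_\delta\leq v+\ell\delta$. For $\delta>0$ they are semiconcave.

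\smallskip
\emph{The envelope is a supersolution.}
Let a smooth $\phi$ touch $v_\delta$ from below at $\xi_0$. Let $p=e^{t_0}\xi_0'$ attain the minimum for $v_\delta(\xi_0)$, and put $k=v_\delta(\xi_0)-t_0$. Take a planar rotation $O$ with $O\xi_0'=\xi_0$. It moves each point of $\Sn$ by at most $|\xi_0-\xi_0'|$. So if $e^t\xi'\notin\Omega$ and $\xi'$ is close to $\xi_0'$, then
$$
\phi(O\xi')\leq v_\delta(O\xi')\leq t+k,
$$
with equality at $p$. Thus $p\in\partial\Omega$, and the radial graph of $\phi\circ O-k$ touches $\partial\Omega$ at $p$ from inside. Since $|p|\geq1$, \eqref{radial} gives
\begin{equation}\label{super}
\Lo\phi(\xi_0)\leq n-|p|H(p)\leq\eps .
\end{equation}

For $\delta>0$, Alexandrov's theorem now yields $\Lo v_\delta\leq\eps$ almost everywhere. The inequality also holds in the sense of distributions. Indeed, if $z_j$ are local mollifications of $v_\delta$, then $\Lo z_j$ is bounded above by semiconcavity and converges a.e. to $\Lo v_\delta$, so Fatou's lemma applies. Hence $v_\delta$ satisfies \eqref{weak}. By weak lower semicontinuity, so does $v$.

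\smallskip
\emph{The envelope is small.}
At a point $p\in\partial\Omega$ closest to the origin, $n-\eps\leq H(p)\leq n/|p|$. Hence $\min v\leq C\eps$. Let $\bar v$ be the mean of $v$. Using $|\nabla v|\leq\ell$ and \eqref{weak} on dyadic annuli of radii $r_j=2^{1-j}$, we find
$$
|v(\xi)-\bar v|\leq C\int_{\Sn}\frac{|\nabla v(\xi')|}{|\xi-\xi'|^{n-1}}\,d\xi'\leq C\sum_{j\geq0}\min\{r_j,\eps r_j^{2-n}\}\leq C\sigma(\eps).
$$
Therefore $0\leq v\leq C\sigma(\eps)$.

\smallskip
\emph{The holes are small.}
Let $K=\{\xi:e^{v(\xi)}\xi\in\Omega\}$. If $\xi\in K$, a minimizer in \eqref{env} has $\xi'\neq\xi$. Moreover $\ell|\xi-\xi'|\leq v(\xi)$, so $|\xi-\xi'|\leq1$ if $\eps_0$ is small. The function $t+\ell|\cdot-\xi'|$ touches $v$ from above at $\xi$. Hence $|\nabla v|\geq\ell/2$ a.e. in $K$, and \eqref{weak} gives
$$
|K|\leq C\eps^{\frac n{n-1}} .
$$

By \eqref{env}, the subgraph $\{e^t\xi:t<v(\xi)\}$ is contained in $\Omega$. If $\xi\notin K$, then $p=e^{v(\xi)}\xi$ lies on $\partial\Omega$. Since $v$ is Lipschitz, near $p$ the domain $\Omega$ contains a cone with vertex $p$ and axis $-\xi$. So $N(p)\cdot\xi>0$, and $e^\tau p\notin\overline\Omega$ for small $\tau>0$.

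Choose smooth functions $h_j>v$ with $|\nabla h_j|\leq1$ and $h_j\to v$ uniformly. Each $\xi\notin K$ lies in only finitely many of the sets $K_j=\{\xi:e^{h_j(\xi)}\xi\in\overline\Omega\}$. Thus $\limsup|K_j|\leq|K|$. The area of the radial graph of $h_j$ over $K_j$ is at most $C|K_j|$. For large $j$, the domain $B'$ bounded by this graph has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We may assume $m<\infty$. Note that $A_0>0$. Indeed, $M$ contains a thin tube which starts on $D$ and is eventually vertical, and the boundary of each $U\in\mathcal U$ has to cut it.

\medskip\noindent
\textbf{Step 1. Existence of minimizers.}
Fix $c\in(0,1)$, and take $\delta>0$ with $(1+\delta^2)^{-1/2}>c$. Let $\phi=x_{n+1}+\delta\sqrt{1+|y|^2}$ and $X=\nabla\phi/|\nabla\phi|$, so that $\dv X>0$. By (H3) the sets $M\cap\{\phi\leq L\}$ are bounded, and $X\cdot N\leq-c$ on $S\cap\{\phi>L\}$ for large $L$. Given $U\in\mathcal U$, apply the divergence theorem in $G=(M\cap\{\phi>L\})\setminus U$. For almost every large $L$ it gives
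\begin{equation}\label{out}
J_c(U\cup G)\leq J_c(U)-\int_G\dv X .
\end{equation}

Next extend $D$ smoothly across $\partial D$. Consider the normal graphs of $t(1+|x|^2)$ over the extension, on the side of $M$. For small $t>0$ they foliate a neighbourhood of $D$ in $M$. Let $X'$ be their unit normal pointing away from $D$.

By orthogonality, $X'\cdot N=O(t)$ on $S$, and the points of a leaf lying in $M$ have base point within $O(t^2)$ of $D$. Since $D$ is minimal and $\Delta_D|x|^2=2n$, linearizing the mean curvature gives $\dv X'\leq-2nt+O(t^2)<0$ in $M$. For almost every small $\tau$, the divergence theorem in $G'=U\cap\{t<\tau\}$ yields
\begin{equation}\label{in}
J_c(U\setminus G')\leq J_c(U)+\int_{G'}\dv X' .
\end{equation}

By \eqref{out} we may minimize among sets with $M\setminus U$ in a fixed bounded region. There $\W$ is bounded, and $J_c$ is lower semicontinuous by \eqref{local}. So a minimizer $U_c\in\mathcal U$ exists. By \eqref{in} it avoids a neighbourhood of $D$, and Theorem \ref{cap} applies to it. This neighbourhood is uniform for $c\geq\frac12$, and the bounded region is uniform for $c\leq\frac12$.

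The function $E(c)=J_c(U_c)$ is concave, being an infimum of affine functions. Hence
$$
a(c)=E(c)-cE'_+(c)
$$
is nondecreasing. Where $E$ is differentiable, $E'(c)=-\W(U_c)$ and $a(c)=\A(U_c)\geq A_0$.

\medskip\noindent
\textbf{Step 2. The torsion function and the singular set.}
Fix $c$ and use the notation of Theorem \ref{cap}. In Steps 2 and 3, derivatives are intrinsic to $\Sigma_0$. Let $g\in C_c^\infty(\Sigma_0\setminus\Gamma)$ with $0\leq g\leq1$.

Exhaust $\Sigma_0\setminus\Gamma$ by smooth relatively compact open sets, and solve $-\Delta u_k=g$ in them with zero boundary values. The $u_k$ increase. By Proposition \ref{bar}, they are bounded by $w_0$ if $\Sigma\subset B_R$. They are then bounded by $Cw_1$ in a strip $\{d<d_0\}$ where $g=0$. The limit $u$ satisfies
\begin{equation}\label{tors}
-\Delta u=g,\qquad 0\leq u\leq C\min\{1,d\} .
\end{equation}
So $u$ vanishes on $\Gamma$ and is smooth up to $\Gamma$. Define
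$$
f=\Big(|\nabla u|^2+\frac2nu\Big)^{1/2}.
$$
Geometrically, $nf(x)$ is the radius $R$ of the barrier $w_0$, centred on the tangent plane at $x$, which agrees with $u$ to first order at $x$. By Hopf's lemma, on each component of $\Sigma_0$ either $f>0$ or $f\equiv0$. Hence $f$ is smooth.

The energy identity for $u_k$ gives $\nabla u\in L^2$. For $x\in\Z$ and small $r$, the Caccioppoli inequality for $u_k$ gives $\int_{B_r(x)}|\nabla u|^2\leq Cr^{-2}\int_{B_{2r}(x)}u^2$. By \eqref{tors},
$$
\int_{\Sigma_0\cap B_r(x)}(1+f^2)\leq
\begin{cases}Cr^n&\text{if }x\in\Z\cap S,\\ Cr^{n-2}&\text{if }x\in\Z\setminus S.\end{cases}
$$
Cover $\Z\cap S$ by finitely many balls with $\sum r_i^{n-2}$ small. Then cover the remaining compact part of $\Z$ by finitely many balls with $\sum r_i^{n-4}$ small. Take the minimum of the usual cut-off functions of these balls. This produces Lipschitz functions $0\leq\zeta_j\leq1$, compactly supported in $\Sigma_0$, with
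\begin{equation}\label{cut}
\zeta_j\to1\ \text{ pointwise},\qquad\int_{\Sigma_0}(1+f^2)|\nabla\zeta_j|^2\to0 .
\end{equation}

\medskip\noindent
\textbf{Step 3. Monotonicity.}
Let $B=\nabla^2u+\frac1nI$. Then $f\nabla f=B\nabla u$, so $|\nabla f|\leq|B|$. Consider the field
$$
Y=\Delta u\,\nabla u-\nabla^2u\,\nabla u=\Big(\frac1n-g\Big)\nabla u-f\nabla f .
$$
The Gauss equation gives $\mathrm{Ric}(\nabla u,\nabla u)=-|\II\nabla u|^2$. By Bochner's formula, and since $u=0$ on $\Gamma$,
$$
\dv Y=g^2-\frac{2g}n+\frac1n-|B|^2+|\II\nabla u|^2,\qquad Y\cdot\eta=H_\Gamma f^2\ \text{ on }\Gamma .
$$
Let $\zeta=\zeta_j$, integrate $\dv(\zeta^2Y)$ and use \eqref{q}. The terms containing $\nabla\zeta\cdot\nabla f$ cancel, and we obtain
\begin{equation}\label{reilly}
Q(\zeta f)=\int_{\Sigma_0}\zeta^2\Big(g^2-\frac{2g}n+\frac1n\Big)-\mathcal R_g(\zeta)
+\int_{\Sigma_0}\Big(f^2|\nabla\zeta|^2+2\Big(\frac1n-g\Big)\zeta\nabla\zeta\cdot\nabla u\Big),
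\end{equation}
where
$$
\mathcal R_g(\zeta)=\int_{\Sigma_0}\zeta^2\big(|B|^2-|\nabla f|^2\big)+\int_{\Sigma_0}\zeta^2\big(|\II|^2f^2-|\II\nabla u|^2\big)+\int_\Gamma\frac{H\zeta^2f^2}{\sin\theta}.
$$
The three integrands in $\mathcal R_g$ are nonnegative. The last integral in \eqref{reilly} tends to zero by \eqref{cut}. Since $f=-\partial_\eta u$ on $\Gamma$, we also have
\begin{equation}\label{bdry}
\int_\Gamma\zeta_jf=\int_{\Sigma_0}(\zeta_jg-\nabla\zeta_j\cdot\nabla u)\to\int_{\Sigma_0}g .
\end{equation}

Suppose that $E_+'$ is differentiable at $c$, which is true for almost every $c$. For $\kappa\in\R$ we have $E(c+\tau)\leq J_c(U_{\kappa\tau})-\tau\W(U_{\kappa\tau})$, where $U_t$ denotes the variation of $U_c$ in Theorem \ref{cap}. Expanding to second order in $\tau$,
$$
E''(c)\leq\kappa^2Q(\varphi)-\frac{2\kappa}{\sin\theta}\int_\Gamma\varphi .
$$
By approximation we may take $\varphi=\zeta_jf$. Choose $\kappa=\frac n{(n-1)\sin\theta}$. Let $j\to\infty$, and then let $g$ increase to $1$ along a sequence which is eventually $1$ on each compact subset of $\Sigma_0\setminus\Gamma$. Since $|\Sigma_0|=a(c)$, \eqref{reilly}, \eqref{bdry} and Fatou's lemma give
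\begin{equation}\label{ode}
E''(c)\leq-\frac n{n-1}\,\frac{a(c)}{1-c^2}-\kappa^2\limsup_{g\uparrow1}\mathcal R_g(1).
\end{equation}
As $a'=-cE''$, the nondecreasing function $\log a$ has derivative at least $\frac n{n-1}\frac c{1-c^2}$ almost everywhere. Consequently
\begin{equation}\label{mono}
\mu(c):=a(c)(\sin\theta)^{\frac n{n-1}}\quad\text{is nondecreasing, and}\quad\mu\geq A_0 .
\end{equation}

\medskip\noindent
\textbf{Step 4. The wet set exhausts $S$.}
We claim that $\overline U_c$ misses any given compact subset of $S$ when $c$ is close to $1$. Otherwise there are $c_j\to1$ and $x_j\in\overline U_{c_j}\cap S$ with $x_j\to x\in S$.

By \eqref{local}, a subsequence of $U_{c_j}$ converges in $L^1_{\rm loc}$ to a set $U$ which locally minimizes the full perimeter among subsets of $M$. Comparing $U_{c_j}$ with $U_{c_j}\setminus B_r(x_j)$, and using the isoperimetric inequality, gives the uniform bound $|U_{c_j}\cap B_r(x_j)|\geq r^{n+1}/C$. Hence $x\in\overline U$. Also $\overline U\cap D=\emptyset$ by Step 1.

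A perimeter minimizer constrained by a smooth obstacle has $C^1$ boundary near every contact point \cite{Mi}. So near a point of $\overline U\cap S$, both $U$ and $M$ are supergraphs in suitable coordinates. The function defining $U$ is a weak supersolution of the minimal surface equation, because shrinking $U$ is allowed. The function defining $M$ is a subsolution by (H2). By the strong maximum principle they coincide locally.

Thus $\overline U\cap S$ is nonempty, open and closed in $S$. It must equal $S$, which is impossible because it misses $\partial D\neq\emptyset$.

\medskip\noindent
\textbf{Step 5. The limit of $\mu$.}
Given $\delta>0$, choose $R$ such that $S\cap\{|y|\geq R\}$ is the graph of $\psi$ and $\sqrt{1+|\nabla\psi|^2}\leq1+\delta$ there. For $c$ close to $1$, Step 4 shows that the wet set consists of $S\cap\{|y|\leq R\}$ and of the graph over $G\cap\{|y|>R\}$. Here $G\subset\R^n$ is a bounded open set containing $\{|y|\leq R\}$, and $\partial G$ lies in the projection of $\Gamma\cup(\Z\cap S)$.

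Apply the divergence theorem on $\Sigma_0$ to $\zeta_j$ times a smooth extension of $N$. By \eqref{young} and \eqref{cut}, this shows that $|\Gamma|:=\Hm^{n-1}(\Gamma)<\infty$. Hence $P(G)\leq|\Gamma|$. Applying it to $\zeta_je_{n+1}$ gives $\int_\Gamma\eta\cdot e_{n+1}=0$. By \eqref{young},
$$
\frac{\sin\theta}{1+\delta}\,|\Gamma|\leq-\sin\theta\int_\Gamma N\cdot e_{n+1}=\cos\theta\int_\Gamma\bar\eta\cdot e_{n+1}.
$$
On the graph of $\psi$ we have $\Delta_Sx_{n+1}=-H\,N\cdot e_{n+1}\geq0$. Integrating over the dry part of $S\cap\{|y|<r\}$ and letting $r\to\infty$, we see that the last integral is at most $n\omega_nm$. So $m\geq0$, and the isoperimetric inequality in $\R^n$ gives
$$
|G|\leq\omega_n\left(\frac{(1+\delta)m}{\sin\theta}\right)^{\frac n{n-1}}.
$$
Finally, $J_c(U_c)\leq J_c(M)=|D|$. Hence, for almost every $c$ close to $1$,
$$
a(c)\leq|D|+\W(U_c)\leq C(R)+(1+\delta)|G| .
$$
Letting $c\to1$ and then $\delta\to0$, we find $\lim_{c\to1}\mu(c)\leq\omega_nm^{n/(n-1)}$. With \eqref{mono}, this proves \eqref{penrose}.

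\medskip\noindent
\textbf{Step 6. Equality.}
Half-catenoids give equality by Example 2. Conversely, let $D$ be outermost and let equality hold. Then $\mu\equiv|D|$. So $E$ is smooth and $\W(U_c)=-E'(c)$ is continuous. Moreover, for every $c$, \eqref{ode} forces $\mathcal R_g(1)\to0$.

As $g\uparrow1$, the functions $u$ converge, in $C^1_{\rm loc}(\Sigma_0)$ and smoothly away from $\Gamma$. The limit $u_*$ solves $-\Delta u_*=1$, vanishes on $\Gamma$ and is positive elsewhere. We have
$$
f^2\big(|B|^2-|\nabla f|^2\big)\geq\frac2nu|B|^2,\qquad|\II|^2f^2-|\II\nabla u|^2\geq\frac2nu|\II|^2 .
$$
Hence $\II=0$ and $\nabla^2u_*=-\frac1nI$. By Hopf's lemma, also $H=0$ on $\Gamma$. Thus each component of $\Sigma_0$ is flat, and on it $u_*=(\rho^2-|x-p|^2)/(2n)$ for some $\rho$ and $p$. Since $\Hm^{n-1}(\Z)=0$, the set $\Z$ cannot disconnect a disc. So the closure of each component is a round disc.

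Next, $\W(U_c)\to0$ as $c\to0$. Indeed $\A(U_c)\to|D|$, so $U_c\to M$ in $L^1$ because $D$ is outermost. The perimeters in $\Omega$ converge, and hence so do the traces on $S$.

The wet sets $S_c=S\setminus\overline U_c$ increase with $c$, up to null sets. This follows from minimality and from the inequality, valid for $c<c'$,
$$
J_c(U_c\cup U_{c'})+J_{c'}(U_c\cap U_{c'})\leq E(c)+E(c')-(c'-c)\Hm^n(S_c\setminus S_{c'}).
$$
Suppose that $H>0$ on a small ball $V\subset S\setminus D$. Then $V$ never meets $\Gamma$, so for each $c$ it is, up to a null set, entirely wet or entirely dry. It is dry for $c$ near $0$ and wet for $c$ near $1$. This makes $\W(U_c)$ jump, a contradiction. Hence $S$ is minimal.

Now $S$ meets the hyperplane of each of our discs at a constant angle along a round sphere. A catenoid has the same Cauchy data. By analyticity and connectedness, $S$ is contained in this catenoid, and all the discs span parallels of it. By (H3), and since $m>0$, its axis is vertical, $S$ contains its upper end, and its neck has radius $m^{1/(n-1)}$.

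The end is dry. By \eqref{young}, the highest disc therefore spans the upper parallel of radius $(m/\sin\theta)^{1/(n-1)}$, and $U_c$ contains the part of the solid catenoid above it. Letting $c\to0$, we see that the solid half-catenoid $U_0$ belongs to $\mathcal U$ and $\A(U_0)\leq\omega_nm^{n/(n-1)}=|D|$. Since $D$ is outermost, $U_0=M$.
\end{proof}

\section{Generalizations}

The envelope \eqref{env} only uses the isometries of the cylinder $\Sn\times\R$, so it is available in the other space forms. Write their metrics as $dr^2+s(r)^2d\xi^2$, with $s=\sinh$ or $s=\sin$. Fix $r_0>0$, with $r_0<\frac\pi2$ in the spherical case, and let $B_r$ now denote geodesic balls.

\begin{theorem}\label{th3}
There are $\eps_0,C>0$, depending only on $n$ and $r_0$, with the following property. Let $\Omega\supset B_{r_0}$ be a domain with smooth nonempty boundary in $\mathbb H^{n+1}$ or $\mathbb S^{n+1}$. Suppose that $H\geq n\,s'(r_0)/s(r_0)-\eps$ with $0<\eps\leq\eps_0$. Then there is a smooth compact domain $B'$ such that
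$$
B_{r_0}\subset B'\subset B_{r_0+C\sigma(\eps)},\qquad\Hm^n(\partial B'\cap\overline\Omega)\leq C\eps^{\frac n{n-1}} .
$$
\end{theorem}

\begin{proof}
With $t=\int_{r_0}^rdr/s$ the metric becomes $s^2(dt^2+d\xi^2)$, and \eqref{radial} becomes $sH_v=ns'/W-\Lo v$. Define $v_\delta$ as in \eqref{env}.

The function $s'/s$ has negative derivative, so the boundary point closest to the centre has $t\leq C\eps$. Hence all minimizers in \eqref{env} satisfy $0\leq t\leq C\eps+3\ell$. After reducing $\ell$ and $\eps_0$, they lie in a fixed compact shell where $s'>0$. In place of \eqref{super} we obtain
$$
\Lo\phi(\xi_0)\leq s\Big(\frac{ns'}s-H\Big)\leq C\eps ,
$$
where the right-hand side is evaluated at the minimizer. The rest of the proof of Theorem \ref{th1} is unchanged.
\end{proof}

\end{document}
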